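# Distance formulae in several variables: higher rank graphs, commuting isometries, and tensor products of nest algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every higher rank graph algebra $\mathfrak L_\Lambda$ is reflexive, and that it is hyperreflexive whenever $\Lambda$ has no sources or has finitely many vertices. In particular $H^\infty(\mathbb T^k)$ is hyperreflexive with a constant independent of $k$, which settles a problem recorded by Kribs and Power. We also prove that every commuting family of isometries generates a hyperreflexive algebra, with constant at most 11. In the opposite direction, one martingale construction gives three counterexamples. The tensor product of the algebras of two infinite nests is never hyperreflexive. Some free semigroupoid algebra is not hyperreflexive. Finally, hyperreflexivity does not imply complete hyperreflexivity.

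## 1. Introduction

For a linear space $\mathcal S$ of operators between Hilbert spaces, put
$$\beta_{\mathcal S}(T)=\sup\{|\langle Tx,y\rangle| : \|x\|,\|y\|\le 1,\ y\perp \mathcal Sx\}.$$
If $\mathcal S$ is a unital algebra, this equals $\sup\|P^\perp TP\|$ over the invariant projections $P$. The space is *reflexive* if $\beta_{\mathcal S}(T)=0$ implies $T\in\mathcal S$. Let $\kappa(\mathcal S)$ be the least constant such that
$$\operatorname{dist}(T,\mathcal S)\le\kappa(\mathcal S)\,\beta_{\mathcal S}(T)\quad\text{for all }T.$$
A weak\*-closed space is *hyperreflexive* if $\kappa(\mathcal S)<\infty$. It is *completely hyperreflexive* if $\mathcal S\bar\otimes B(\ell^2)$ is hyperreflexive.

### Previously known results

*Nest algebras.* Arveson [1] proved that nest algebras have $\kappa\le1$. Davidson and Power [7] constructed a commutative subspace lattice algebra that is not hyperreflexive. Their construction, and its generalization by Larson [13], use an unbounded number of tensor factors.

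*Graph algebras.* Davidson [4] proved $\kappa(H^\infty(\mathbb T))\le19$ on the Hardy space. Davidson and Pitts [6] proved hyperreflexivity of the free semigroup algebras $\mathfrak L_n$. Bercovici [3] obtained $\kappa\le3$ whenever the commutant contains two isometries with orthogonal ranges. Jaëck and Power [10] treated all finite directed graphs.

For higher rank graphs, Kribs and Power [12] proved reflexivity when there are no "multiplicity one relational radiating vertices", and hyperreflexivity under a double cycle condition. They recorded the hyperreflexivity of $H^\infty(\mathbb T^k)$, $k\ge2$, as unresolved. Ptak [15] proved the weaker property of 2-hyperreflexivity for the space of Toeplitz operators on the torus.

*Isometries.* Commuting families of isometries are reflexive (Bercovici [2]). Hyperreflexivity was known for one isometry [11] and for tuples of isometries with orthogonal ranges [9].

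*Complete hyperreflexivity.* Whether hyperreflexivity implies complete hyperreflexivity is asked in [10], [5] and [8]. A universal constant for all von Neumann algebras has recently been announced [14]. We do not use that result.

### New results

**Theorem A.** *Let $\Lambda$ be a $k$-graph.*

1. *$\mathfrak L_\Lambda$ is reflexive.*
2. *If $\Lambda$ has no sources, then $\kappa(\mathfrak L_\Lambda)\le14$. If also $k\ge2$, then $\kappa(\mathfrak L_\Lambda)\le4+\sqrt2$.*
3. *If $\Lambda$ has finitely many vertices, then $\mathfrak L_\Lambda$ is hyperreflexive.*
4. *For every $k\ge1$, the algebra $H^\infty(\mathbb T^k)$ on $H^2(\mathbb T^k)$ has $\kappa\le2+\sqrt2$.*

**Theorem B.** *The unital weak\*-closed algebra generated by any commuting family of isometries, on any Hilbert space, has $\kappa\le11$. In particular, $H^\infty(\mathbb B_d)$ on the Hardy space of the ball has $\kappa\le 11$ for every $d$.*

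**Theorem C.**

1. *For nests $\mathcal N_1,\mathcal N_2$, the algebra $\operatorname{Alg}\mathcal N_1\bar\otimes\operatorname{Alg}\mathcal N_2$ is hyperreflexive if and only if at least one of the nests is finite.*
2. *There is a locally finite directed tree $G$, with exactly one source, such that $\mathfrak L_G$ is not hyperreflexive.*
3. *There is a unital weak\*-closed algebra $\mathcal A$ on a separable Hilbert space such that $\kappa(\mathcal A)\le8$ but $\mathcal A\bar\otimes B(\ell^2)$ is not hyperreflexive.*

By C(1), Arveson's formula fails, with any constant, already for two commuting nests. By C(2), the hypotheses of A(2) and A(3) cannot simply be dropped. Part C(3) answers the question from [5, 8, 10]. To my knowledge these theorems are new, apart from the special cases credited above and the easy "if" direction of C(1). The constants are not claimed to be optimal.

## 2. Preliminaries and a transport lemma

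In this section $\mathcal A\subset B(H)$ is a unital algebra, $T\in B(H)$, and $\beta=\beta_{\mathcal A}(T)$. Distances to weak\*-closed spaces are attained, and are computed by duality with the preannihilator. We use three standard facts.

**(P1)** *Let $P_1,P_2,\dots$ be pairwise orthogonal invariant projections with sum $P$. Then $\|PTP-\sum P_iTP_i\|\le2\beta$. If $P=I$, then also $\beta_{\mathcal A}(\sum P_iTP_i)\le\beta$.*

Indeed, $\sum P_iTP_i$ is the average of $UTU$ over all $U=\sum\pm P_i=P_+-P_-$, and $PTP-UTU=2(P_+TP_-+P_-TP_+)$. If $P=I$, each $U$ is a unitary in $\mathcal A'$.

**(P2)** *If $U\in\mathcal A'$ is unitary, then $\|T-U^*TU\|\le4\beta$.*

Each spectral projection $E$ of $U$ reduces $\mathcal A$, so $\|[T,E]\|\le\beta$. The real and imaginary parts of $U$ are averages of symmetries $2E-I$.

**(P3)** *Let $J:X\to H$ and $J':Y\to H$ be isometries, and let $\mathcal S=J'^*\mathcal AJ$. If $J'\mathcal SJ^*\subset\mathcal A$, then $\kappa(\mathcal S)\le\kappa(\mathcal A)$.*

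For $Z\in B(X,Y)$ we have $\operatorname{dist}(Z,\mathcal S)\le\operatorname{dist}(J'ZJ^*,\mathcal A)$. Also $y\perp\mathcal Ax$ implies $J'^*y\perp\mathcal SJ^*x$, so $\beta_{\mathcal A}(J'ZJ^*)\le\beta_{\mathcal S}(Z)$.

The next lemma drives the positive results. It moves a matrix coefficient of $T$ arbitrarily far at a fixed cost.

**Lemma 2.1.** *Let $R\in\mathcal A'$ be a partial isometry whose initial space $H_0$ is invariant for $\mathcal A$. Let $x,y\in H_0$, and put $D=\langle TRx,Ry\rangle-\langle Tx,y\rangle$.*

*(a) If $RH_0\subset H_0$ and $R^*x=R^*y=0$, then $|D|\le(1+\sqrt2)\beta\|x\|\|y\|$.*

*(b) If $RH_0\perp H_0$, then $|D|\le2\beta\|x\|\|y\|$.*

*Proof.* (a) For $|a|<1$ put $y_a=\sum_{n\ge0}\bar a^nR^ny$. This is an orthogonal sum, and $R^*y_a=\bar ay_a$. Hence $y_a$ is orthogonal to $(R-a)\mathcal Ax=\mathcal A(R-a)x$. The holomorphic function $F(a)=\langle T(R-a)x,y_a\rangle$ therefore satisfies
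$$|F(a)|\le\beta\left(\frac{1+|a|^2}{1-|a|^2}\right)^{1/2}\|x\|\|y\|.$$
Since $F'(0)=D$, Cauchy's estimate on the circle $|a|^2=\sqrt2-1$ gives the claim.

(b) For $\epsilon=\pm1$ we have $y-\epsilon Ry\perp\mathcal A(x+\epsilon Rx)$. The average of $\langle T(x+\epsilon Rx),y-\epsilon Ry\rangle$ over the two signs is $-D$. ∎

**Corollary 2.2.** *If $V\in\mathcal A'$ is an isometry with $\bigcap_nV^nH=0$, then $\operatorname{dist}(T,\{V\}')\le(2+\sqrt2)\beta$.*

*Proof.* Following [1, 4], let $\Phi(Z)$ be the weak Banach limit of $V^{*n}ZV^n$. Since $\bigcup_n\ker V^{*n}$ is dense, Lemma 2.1(a) with $R=V^n$ gives $\|T-\Phi(T)\|\le(1+\sqrt2)\beta$.

By Arveson's formula there is $B$ leaving every $V^nH$ invariant, with $\|T-B\|\le\beta$. Then $V^*\Phi(B)V=\Phi(B)$ and $\Phi(B)VH\subset VH$. Thus $\Phi(B)$ commutes with $V$. Finally, $\|\Phi(T)-\Phi(B)\|\le\beta$. ∎

## 3. Higher rank graphs

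A *$k$-graph* is a countable category $\Lambda$ with a degree functor $d:\Lambda\to\mathbb Z_+^k$ having unique factorization: if $d(\lambda)=m+n$, then $\lambda=\mu\nu$ for unique $\mu,\nu$ of degrees $m,n$. We write $\Lambda^0$ for the vertices and $r,s$ for the range and source maps. An *edge of colour $i$* is a path whose degree is the $i$th unit vector. The graph has *no sources* if every vertex is the range of a path of every degree.

Paths compose from right to left. Thus $v\Lambda=r^{-1}(v)$ and $\Lambda v=s^{-1}(v)$, and $\mu$ is an *initial segment* of $\lambda$ if $\lambda\in\Lambda\mu$.

On $H=\ell^2(\Lambda)$, put $L_\lambda\xi_\mu=R_\mu\xi_\lambda=\xi_{\lambda\mu}$, interpreted as zero when the product is undefined. The algebra $\mathfrak L=\mathfrak L_\Lambda$ is the weakly closed span of the $L_\lambda$. By [12, Proposition 2.3],
$$\mathfrak L_\Lambda=\{R_\mu:\mu\in\Lambda\}'.\tag{1}$$

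The spaces $H_v=\ell^2(\Lambda v)$ reduce $\mathfrak L$. The operator $R_\mu$ maps its initial space $H_{r(\mu)}$ onto $\ell^2(\Lambda\mu)\subset H_{s(\mu)}$. For $U\subset\Lambda^0$ put $H_U=\bigoplus_{v\in U}H_v$.

By (P1), at the cost of adding 2 to the constant, **we assume throughout this section that $T=\bigoplus_vT_v$ is block diagonal.** There is no cost if $\Lambda$ has one vertex. Put $\beta=\beta_{\mathfrak L}(T)$.

**Proof of A(1).** Suppose $\beta=0$. If $r(\mu)\ne s(\mu)$, Lemma 2.1(b) gives $R_\mu^*TR_\mu=T_{r(\mu)}$. Since $T$ leaves the range of $R_\mu$ invariant, it commutes with $R_\mu$. If $\mu$ is a cycle of positive length at $v$, the same conclusion follows from Corollary 2.2 on $H_v$. Now apply (1). ∎

### 3.1. Wide and thin sets of vertices

Call $U\subset\Lambda^0$ *forward closed* if $s(\lambda)\in U$ implies $r(\lambda)\in U$. In that case $\Lambda U$ is a $k$-graph with Fock space $H_U$, and $\mathfrak L_{\Lambda U}$ is the weak closure of $\mathfrak L|_{H_U}$. Put
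$$\delta_U=\operatorname{dist}(T|_{H_U},\mathfrak L_{\Lambda U}).$$

Call $U$ *wide* if, for every finite $F\subset\Lambda$ and all $v_1,\dots,v_n\in U$ (repetitions allowed), there are $\mu_i\in v_i\Lambda$ such that
$$F\cap\Lambda\mu_i=\emptyset,\qquad F\mu_j\cap\Lambda\mu_i=\emptyset\quad(i\ne j).\tag{2}$$
The paths $\mu_i$ need not start in $U$.

**Lemma 3.1.** *If $U$ is forward closed and wide, then $\delta_U\le(2+\sqrt2)\beta$.*

*Proof.* By (1), $\mathfrak L_{\Lambda U}$ is defined by linear equations, each involving at most two matrix entries. By Hahn–Banach, the functionals involving only finitely many entries are norm dense in its preannihilator. Let $\phi$ be such a functional, with $\|\phi\|\le1$. It suffices to bound $|\phi(T|_{H_U})|$.

We may replace $\phi$ by its block diagonal part. The singular value decomposition then gives
$$\phi=\sum_{i=1}^n\langle\,\cdot\,x_i,y_i\rangle,\qquad\sum\|x_i\|^2\le1,\quad\sum\|y_i\|^2\le1,$$
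where $v_i\in U$ and the vectors $x_i,y_i\in H_{v_i}$ are supported in a finite set $F$.

Choose $\mu_i$ as in (2), and put $x_i'=R_{\mu_i}x_i$ and $y_i'=R_{\mu_i}y_i$. The $x_i'$ are pairwise orthogonal, and so are the $y_i'$. For $A\in\mathfrak L$,
$$\langle Ax_i',y_j'\rangle=0\quad(i\neq j),\qquad\langle Ax_i',y_i'\rangle=\langle Ax_i,y_i\rangle.$$
Thus $\sum\epsilon_iy_i'\perp\mathfrak L\sum\epsilon_ix_i'$ for every choice of signs. Averaging over the signs gives $|\sum\langle Tx_i',y_i'\rangle|\le\beta$.

By (2), $R_{\mu_i}^*x_i=R_{\mu_i}^*y_i=0$. Lemma 2.1 therefore shows that the last sum differs from $\phi(T|_{H_U})$ by at most $(1+\sqrt2)\beta$. ∎

Call a nonempty set $W\subset\Lambda^0$ *thin* in either of the following cases:

- $W$ is a single vertex that receives no edge.
- $W$ is the vertex set of a disjoint union of simple cycles, all of the same colour, and its vertices receive no other edges.

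The complement of a thin set is forward closed.

**Lemma 3.2.** *If $W$ is thin and $U=\Lambda^0\setminus W$, then*
$$\operatorname{dist}(T,\mathfrak L)\le(2+\sqrt2)\beta+k(5\beta+\delta_U).$$

*Proof.* Let $P=\sum_{w\in W}L_w$, and note that $PH\subset H_W$. We approximate $TP$ and $TP^\perp$ separately.

*The operator $TP$.* Suppose first that $W=\{w\}$ receives no edge. Then $L_\lambda=\langle\,\cdot\,,\xi_w\rangle\xi_\lambda$ for $\lambda\in\Lambda w$, so $TP=\langle\,\cdot\,,\xi_w\rangle T\xi_w\in\mathfrak L$.

In the second case, let $V=\sum R_e$, summed over the edges of the cycles. This is an isometry on $H_W$ that increases path length. Corollary 2.2 gives $A\in B(H_W)$ commuting with $V$, such that $\|T|_{H_W}-A\|\le(2+\sqrt2)\beta$. Replace $A$ by its block diagonal part and extend it by zero. The estimate persists, and $A$ now commutes with $R_e$ for each edge $e$ of the cycles.

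Every other edge $e$ has $r(e)\in U$, so $R_eA=0$ and $PR_e=R_eP=0$. Hence $AP\in\mathfrak L$ by (1). In both cases, $\operatorname{dist}(TP,\mathfrak L)\le(2+\sqrt2)\beta$.

*The operator $TP^\perp$.* Choose $B\in\mathfrak L_{\Lambda U}$ with $\|T|_{H_U}-B\|=\delta_U$. Define $\widetilde B$ on finitely supported vectors by
$$\widetilde B\xi_\lambda=\begin{cases}R_\lambda B\xi_{r(\lambda)},&r(\lambda)\in U,\\0,&r(\lambda)\in W.\end{cases}$$
It commutes with every $R_\mu$ and agrees with $B$ on $H_U$. It remains to estimate $T-\widetilde B$ on $P^\perp H_W=\ell^2(U\Lambda W)$.

Let $\Gamma_i$ be the set of paths of colour $i$ from $W$ to $U$ whose only vertex in $U$ is the last. By unique factorization, the sets $\Lambda\mu$, $\mu\in\Gamma_i$, are pairwise disjoint.

As $i$ varies, these sets cover $U\Lambda W$. Indeed, if $\lambda\in U\Lambda W$ involves a colour $i$ not used inside $W$, factor it so that its first edge has colour $i$. That edge lies in $\Gamma_i$. Otherwise $\lambda$ has a single colour, and we stop it at its first exit from $W$.

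Fix $i$. Put $Q_\mu=R_\mu R_\mu^*$ for $\mu\in\Gamma_i$, and $Q=\sum Q_\mu$. These projections are invariant. By (P1) and Lemma 2.1(b),
$$\Big\|TQ-\sum Q_\mu TQ_\mu\Big\|\le3\beta,\qquad\|R_\mu^*TR_\mu-T_{r(\mu)}\|\le2\beta.$$
Since $\widetilde BQ=\sum R_\mu BR_\mu^*$, it follows that $\|(T-\widetilde B)Q\|\le5\beta+\delta_U$.

Summing over the colours bounds $TP^\perp-\widetilde B$ by $k(5\beta+\delta_U)$ on $H_W$. On the complementary block $H_U$ its norm is $\delta_U$. In particular $\widetilde B$ is bounded, so it belongs to $\mathfrak L$ by (1). ∎

### 3.2. Proof of A(2) and A(4)

Suppose $k\ge2$ and there are no sources. Given $F$ and $v_1,\dots,v_n$, let $p$ exceed the length of every path in $F$. Choose $\mu_i\in v_i\Lambda$ with
$$d(\mu_i)=(pi,\ p(n+1-i),\ 0,\dots,0).$$
Comparison of degrees gives (2). Thus $\Lambda^0$ is wide, and Lemma 3.1 gives $\kappa\le4+\sqrt2$. For one vertex it gives $\kappa\le2+\sqrt2$. Taking $\Lambda=\mathbb Z_+^k$ proves A(4) for $k\ge2$. The case $k=1$ of A(4) is Corollary 2.2.

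Now let $\Lambda$ be a 1-graph with no sources. Let $W$ be the set of vertices on simple cycles with no entrance, so that $W$ is thin or empty. Put $U=\Lambda^0\setminus W$.

We claim that, for $v\in U$, the set $v\Lambda$ contains an infinite *antichain*: a set in which no path is an initial segment of another. The paths of positive length that end at $v$ and do not visit $v$ earlier form an antichain. Suppose it is finite. Since there are no sources, every backward walk from $v$ then returns to $v$. If there were only one first-return cycle at $v$, it would be simple and have no entrance. Hence there are two, say $a$ and $b$, and $\{ab^m:m\ge0\}$ is an infinite antichain.

Given $F$ and $v_1,\dots,v_n\in U$, take for each $i$ an antichain of $n^2$ paths in $v_i\Lambda$, none an initial segment of a member of $F$. Choose the $\mu_i$ from these sets uniformly and independently. For $i\ne j$, the probability that $\mu_i$ is an initial segment of $\mu_j$ is at most $n^{-2}$. For some choice, therefore, the sets $\Lambda\mu_i$ are pairwise disjoint.

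Thus $U$ is wide. Lemmas 3.1 and 3.2 give
$$\kappa(\mathfrak L)\le2+(2+\sqrt2)+5+(2+\sqrt2)<14.\qquad∎$$

### 3.3. Proof of A(3)

We use induction on the number of vertices. If there is a thin set with complement $U$, then $\delta_U\le\kappa(\mathfrak L_{\Lambda U})\beta$, with $\delta_U=0$ if $U$ is empty. Lemma 3.2 completes the inductive step. Suppose there is no thin set. We show that $\Lambda^0$ is wide.

Every vertex can be reached from a strongly connected component $C$ that no edge enters from outside. For each such $C$, we claim that there are cycles $a,b$ at a common vertex $w\in C$ such that either

- (i) $d(a)=d(b)$ and $a\ne b$, or
- (ii) $d(a)$ and $d(b)$ are incomparable.

Since $C$ is not thin, it contains an edge. If all its edges have one colour, it is not a single cycle. Some vertex then has distinct first-return cycles $a',b'$, and $a=a'b'$, $b=b'a'$ satisfy (i).

If $C$ has edges of two colours, take a cycle containing both. Refactoring its powers gives arbitrarily long paths of each of these colours inside $C$. As $C$ is finite, it contains a monochromatic cycle of each of the two colours. Travel from $w$ to one of them, wind around it many times, and return. Doing this for each colour gives cycles satisfying (ii).

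Fix $w,a,b$ for each such component. Given $F$ and $v_1,\dots,v_n$, choose for each $i$ a component from which $v_i$ can be reached, and a path $\alpha_i\in v_i\Lambda w$. Let $p$ exceed all lengths in $F\cup\bigcup_jF\alpha_j$. Using the cycles of the chosen component, put
$$\gamma_i=a^{pi}b^{p(n+1-i)},\qquad\mu_i=\alpha_i\gamma_i.$$

The first condition in (2) holds by length. For the second, let $i\ne j$. If the components differ, then $\mu_i$ and $\mu_j$ have different sources. If they agree and (i) holds, then $\gamma_i,\gamma_j$ are distinct paths of equal degree, so $\Lambda\gamma_i\cap\Lambda\gamma_j=\emptyset$. If (ii) holds, some coordinate of $d(\gamma_i)-d(\gamma_j)$ is at least $p$. In every case (2) follows, and Lemma 3.1 applies. ∎

## 4. Commuting isometries

Let $\Sigma$ be a unital commutative semigroup of isometries on $H$, and let $\mathcal A$ be its weak\*-closed span. By Itô's extension theorem [18, §I.6], $\Sigma$ extends to a semigroup of unitaries $(U_V)_{V\in\Sigma}$ on a space $K\supset H$ in which $K_0=\bigcup_VU_V^*H$ is dense. Let $M$ be the abelian von Neumann algebra generated by the $U_V$, and let $\mathcal B\subset M$ be their weak\*-closed span.

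We need a form of Bercovici's factorization theorem [2], and include a proof.

**Lemma 4.1.** *For $\phi\in M_*$ and $\eta>0$, there are $x\in H$ and $y\in K$ with $\phi=\langle\,\cdot\,x,y\rangle$ and $\|x\|\|y\|\le\|\phi\|+\eta$.*

*Proof.* Identify $M$ with a space $L^\infty$ and $M_*$ with $L^1$. For $\xi\in K$, define $|\xi|\in L^2_+$ by $\langle f\xi,\xi\rangle=\int f|\xi|^2$. Then $\||\xi|\|_2=\|\xi\|$, and $|\xi+\xi'|\le|\xi|+|\xi'|$ almost everywhere. Every normal positive functional on an abelian von Neumann algebra is a vector functional, and $|U_V^*x|=|x|$. Hence $\{|x|:x\in H\}$ is dense in $L^2_+$.

Let $h\in L^1$ represent $\phi$, and put $g=|h|^{1/2}$. Fix $0<\varepsilon<1$ and put $t_n=1+2^{-n}\varepsilon$. We use the implication
$$|x|\ge t_ng-|e|\quad\Longrightarrow\quad\big\|g\,1_{\{|x|<t_{n+1}g\}}\big\|_2\le\frac{\|e\|_2}{t_n-t_{n+1}}.\tag{3}$$

We construct $x_n\in H$ such that $g_n=g\,1_{\{|x_n|<t_ng\}}$ satisfies $\|g_n\|_2<2^{-n}\varepsilon$. By (3), we can start with $|x_1|$ sufficiently close to $t_0g$, and with $\|x_1\|\le t_0\|g\|_2+\varepsilon$.

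Given $x_n$, choose $z\in H$ with $|z|=4g_n+e$, where $\|e\|_2$ is small, and put $x_{n+1}=x_n+z$. On $\{|x_n|<t_ng\}$ use $|x_{n+1}|\ge|z|-|x_n|$. On its complement use $|x_{n+1}|\ge|x_n|-|z|$. Since $t_n\le2$, both give $|x_{n+1}|\ge t_ng-|e|$. By (3), a sufficiently small $\|e\|_2$ gives the required bound on $g_{n+1}$, together with $\|z\|\le5\cdot2^{-n}\varepsilon$.

The limit $x=\lim x_n\in H$ satisfies $\|x\|\le(1+\varepsilon)\|g\|_2+6\varepsilon$. Since $|x_n|\ge g-g_n$, we have $|x|\ge g$. Therefore
$$|\phi(f)|\le\int|f|\,|x|\,g\le\|fx\|\,\|g\|_2\qquad(f\in M).$$
The Riesz representation theorem supplies $y$ with $\|y\|\le\|g\|_2$. As $\|g\|_2^2=\|\phi\|$, a small $\varepsilon$ finishes the proof. ∎

**Proof of Theorem B.** Let $T\in B(H)$ and $\beta=\beta_{\mathcal A}(T)$. Fix an invariant mean on $\Sigma$, and let $Y$ be the weak mean of $U_V^*(T\oplus0)U_V$. Then $Y\in M'$, and $T_0=P_HY|_H$ is the mean of $V^*TV$.

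*Step 1: $\|T-T_0\|\le6\beta$.* Every member of $\Sigma$ maps $H_u=\bigcap_VVH$ onto itself, so $H_u$ reduces $\mathcal A$. Its orthogonal complement $H_s$ is the closure of the directed union of the spaces $\ker W^*$, $W\in\Sigma$.

For $x,y\in\ker W^*$, apply Lemma 2.1(a) with $R=VW$ and take the mean over $V$. By invariance of the mean, the $H_s$ diagonal block of $T-T_0$ has norm at most $(1+\sqrt2)\beta$. By (P2), the $H_u$ diagonal block has norm at most $4\beta$. The off-diagonal parts of $T$ and of $T_0$ each have norm at most $\beta$. This proves Step 1.

*Step 2: for $x\in K_0$ and $y\in K$,*
$$y\perp\mathcal Bx\quad\Longrightarrow\quad|\langle Yx,y\rangle|\le\beta\|x\|\|y\|.\tag{4}$$
Since $Y$ commutes with the $U_V$, we may assume $x\in H$. Then $P_HU_Vy\perp\mathcal AVx$, so $|\langle TVx,P_HU_Vy\rangle|\le\beta\|x\|\|y\|$. Take the mean over $V$.

*Step 3: there is $f\in M$ with $\|Y-f\|\le2\beta$.* Let $x\in K_0$. The restriction of $M$ to $\overline{Mx}$ is maximal abelian. Hence the compression of $Y$ to this space is the restriction of some $f_x\in M$ with $\|f_x\|\le\|Y\|$. By (4), $\|Yx-f_xx\|\le\beta\|x\|$.

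The uniform bound on $f_x$ and the density of $K_0$ give $\operatorname{dist}(Yx,Mx)\le\beta\|x\|$ for every $x\in K$. Thus $\beta_M(Y)\le\beta$. Abelian von Neumann algebras have $\kappa\le2$ (Rosenoer [16]), which gives $f$.

*Step 4.* Let $\phi\in M_*$ annihilate $\mathcal B$, and factor it as in Lemma 4.1. Then $y\perp\mathcal Bx$, so (4) and Step 3 give $|\phi(f)|\le3\beta\|x\|\|y\|$. Hence there is $b\in\mathcal B$ with $\|f-b\|\le3\beta$. Now $b|_H\in\mathcal A$, and
$$\|T-b|_H\|\le(6+2+3)\beta.$$

Finally, inner functions act as commuting isometries on the Hardy space of the ball. By Aleksandrov's theorem they are weak\*-dense in the unit ball of $H^\infty(\mathbb B_d)$; see [17]. This proves the last assertion. ∎

## 5. A martingale obstruction

Fix positive integers $N,m_1,\dots,m_N$, and put $n=2\sum_jm_j$. Give the finite set
$$\Omega=\prod_{j=1}^N\{\pm1\}^{n\times m_j}$$
the uniform probability measure. Its coordinates $D_1,\dots,D_N$ are independent random sign matrices. Let $\mathcal F_j$ be the $\sigma$-algebra generated by $D_1,\dots,D_j$, with $\mathcal F_0$ trivial. Let $\mathbb E_j$ be the corresponding conditional expectation. Put
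$$X_j=L^2(\mathcal F_j;\mathbb C^{m_j}),\qquad X=\bigoplus_{j=1}^NX_j,\qquad Y=L^2(\Omega;\mathbb C^n).$$

Let $\mathcal S\subset B(X,Y)$ consist of the maps $x\mapsto\sum_jB_jx_j$, where the $B_j$ are arbitrary $n\times m_j$ matrix functions on $\Omega$. Define
$$T_jx=m_j^{-1/2}\,\mathbb E_{j-1}(D_jx_j),\qquad T=\sum_{j=1}^NT_j.$$

**Lemma 5.1.** $\operatorname{dist}(T,\mathcal S)\ge\sqrt{N/2}$.

*Proof.* Let $\Pi(\omega)$ be the projection of $\mathbb C^n$ onto the orthogonal complement of all the columns of $D_1(\omega),\dots,D_N(\omega)$. Then $t=\mathbb E\operatorname{tr}\Pi\ge n/2$. For the standard basis $e_1,\dots,e_n$, put
$$x^i=(m_j^{-1/2}D_j^*e_i)_{j=1}^N,\qquad y^i=\Pi e_i,\qquad\phi(Z)=\sum_{i=1}^n\langle Zx^i,y^i\rangle.$$
We have $\sum\|x^i\|^2=Nn$ and $\sum\|y^i\|^2=t$, so $\|\phi\|\le\sqrt{Nnt}$.

On an element of $\mathcal S$, the value of $\phi$ is $\sum_jm_j^{-1/2}\mathbb E\operatorname{tr}(B_jD_j^*\Pi)=0$. On the other hand, $\mathbb E_{j-1}(D_jD_j^*)=m_jI$, so $Tx^i=Ne_i$ and $\phi(T)=Nt$. The distance is therefore at least $\sqrt{Nt/n}\ge\sqrt{N/2}$. ∎

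The next lemma bounds the rank one tests of $T$. It allows a multiplicity that grows from level to level.

**Lemma 5.2.** *Let $Q_0\le\dots\le Q_N$ be coordinate projections on $\mathbb C^L$ such that*
$$m_j\ge3N(\operatorname{rank}Q_{j-1})^2\qquad(1\le j\le N).$$
*Suppose that $x\in\bigoplus_jX_j\otimes Q_j\mathbb C^L$, $y\in Y\otimes\mathbb C^L$, and $y\perp(\mathcal S\otimes I)x$. Then*
$$\Big|\sum_j\langle(T_j\otimes Q_{j-1})x,y\rangle\Big|\le2\|x\|\|y\|.$$

*Proof.* Write $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_{\rm op}$ for the trace, Hilbert–Schmidt and operator norms of a matrix.

Regard $x_j=x_jQ_j$ as an $\mathcal F_j$-measurable $m_j\times L$ matrix function, and $y$ as an $n\times L$ matrix function. The orthogonality hypothesis says that $x_jy^*=0$ pointwise, for every $j$.

Put $y_j=(\mathbb E_jy)Q_j$. These are the images of $y$ under an increasing sequence of orthogonal projections, so
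$$\sum_j\|y_j-y_{j-1}\|^2\le\|y\|^2.\tag{5}$$
Also $x_jy_j^*=\mathbb E_j(x_jy^*)=0$. Hence
$$Z_j:=x_jy_{j-1}^*=x_j(y_{j-1}-y_j)^*.\tag{6}$$
The $j$th term of the sum to be estimated equals $m_j^{-1/2}\,\mathbb E\operatorname{tr}(D_jZ_j)$.

Let $P_j$ be the projection onto the column space of $y_{j-1}$. It is $\mathcal F_{j-1}$-measurable, has rank at most $l=\operatorname{rank}Q_{j-1}$, and satisfies $Z_j=Z_jP_j$. Put
$$\delta_j=\|m_j^{-1}P_jD_jD_j^*P_j-P_j\|_2.$$

Conditionally on $\mathcal F_{j-1}$, the matrix $P_jD_jD_j^*P_j$ is a sum of $m_j$ independent copies of $uu^*$, where $u=P_j\epsilon$ and $\epsilon$ is a random sign vector. Each copy has mean $P_j$. For every unit vector $f$ we have $\mathbb E|\langle\epsilon,f\rangle|^4\le3$. Expanding $u$ in an orthonormal basis of the range of $P_j$ shows that the conditional mean of $\|uu^*\|_2^2=\|u\|^4$ is at most $3l^2$. Therefore
$$\mathbb E_{j-1}\delta_j^2\le3l^2/m_j\le1/N.\tag{7}$$

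Since $m_j^{-1/2}\|P_jD_j\|_{\rm op}\le1+\delta_j$, the two expressions in (6) give
$$m_j^{-1/2}|\operatorname{tr}(D_jZ_j)|\le(1+\delta_j)\|Z_j\|_1\le\|x_j\|_2\|y_j-y_{j-1}\|_2+\delta_j\|x_j\|_2\|y_{j-1}\|_2.$$
Take expectations, and use Cauchy–Schwarz, (7), and the $\mathcal F_{j-1}$-measurability of $y_{j-1}$. The $j$th term has modulus at most
$$\|x_j\|\,\|y_j-y_{j-1}\|+N^{-1/2}\|x_j\|\,\|y\|.$$
Summing over $j$ and using (5) proves the lemma. ∎

Taking every $Q_j=I$, the two lemmas give
$$\kappa(\mathcal S\otimes I_L)\ge\sqrt{N/8}\qquad\text{whenever every }m_j\ge3NL^2.\tag{8}$$

### The associated tree

The space $X$ has an orthonormal basis indexed by the pairs $(q,a)$, where $1\le j\le N$, $q$ is an atom of $\mathcal F_j$, and $1\le a\le m_j$. The space $Y$ has an orthonormal basis indexed by the pairs $[\omega,i]$, where $\omega\in\Omega$ and $1\le i\le n$.

Take these indices, together with a root, as the vertices of a directed tree with the following edges:

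- For each atom $q$ of $\mathcal F_j$, there is a chain $(q,1)\to\dots\to(q,m_j)$.
- If $j=1$, there is an edge from the root to $(q,1)$. If $j>1$, there is an edge $(q',m_{j-1})\to(q,1)$, where $q'$ is the atom of $\mathcal F_{j-1}$ containing $q$.
- There is an edge $(\{\omega\},m_N)\to[\omega,i]$ for all $\omega$ and $i$.

Write $v\preceq w$ if there is a path from $v$ to $w$. Then $(q,a)\preceq[\omega,i]$ exactly when $\omega\in q$. Consequently, in terms of matrix units,
$$\mathcal S=\operatorname{span}\{e_{wv}:\ v\text{ indexes }X,\ w\text{ indexes }Y,\ v\preceq w\}.\tag{9}$$

## 6. Proof of Theorem C

### 6.1. Two nests

Suppose both nests are infinite. Take $m_j=3N$ for all $j$, and let $p$ be the number of vertices of the tree.

Number the vertices by order of first visit in a depth-first search, obtaining $\sigma(v)\in\{1,\dots,p\}$. Repeat with the order of the children reversed at every vertex, obtaining $\tau(v)$. Ancestors come first in both numberings, while incomparable vertices occur in opposite orders. Thus
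$$v\preceq w\iff\sigma(v)\le\sigma(w)\ \text{ and }\ \tau(v)\le\tau(w).\tag{10}$$

Choose $M_0\supsetneq\dots\supsetneq M_p$ in $\mathcal N_1$, and unit vectors $f_i\in M_{i-1}\ominus M_i$. If $i<i'$, then $\langle\,\cdot\,,f_i\rangle f_{i'}\in\operatorname{Alg}\mathcal N_1$. If $i>i'$, then $f_{i'}\perp(\operatorname{Alg}\mathcal N_1)f_i$. Choose vectors $g_i$ for $\mathcal N_2$ in the same way.

Embed $X$ and $Y$ by sending the basis vector indexed by $v$ to $f_{\sigma(v)}\otimes g_{\tau(v)}$. Their index sets are disjoint. By (9) and (10), these embeddings satisfy the hypothesis of (P3), with corner $\mathcal S$. Hence (8) gives
$$\kappa(\operatorname{Alg}\mathcal N_1\bar\otimes\operatorname{Alg}\mathcal N_2)\ge\sqrt{N/8}\qquad\text{for every }N.$$

Conversely, suppose $\mathcal N_2$ is a finite nest on $H_2$. Given an operator $Z$, let $\beta$ be its seminorm for the tensor product. Arveson's formula gives
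$$A\in\operatorname{Alg}(\mathcal N_1\otimes I)=\operatorname{Alg}\mathcal N_1\bar\otimes B(H_2)$$
with $\|Z-A\|\le\beta$. Relative to the atoms of $\mathcal N_2$, each of the finitely many forbidden blocks of $A$ has norm at most $2\beta$. Deleting them gives an element of the tensor product within a fixed multiple of $\beta$ from $Z$. ∎

### 6.2. A free semigroupoid algebra

For each $N$, build the tree of Section 5 with parameters defined recursively by
$$l_0=N,\qquad m_j=3Nl_{j-1}^2,\qquad l_j=l_{j-1}+m_j.$$
Take a ray $o_1\to o_2\to\cdots$, and identify the root of the $N$th tree with $o_N$. The result is a locally finite tree $G$ whose only source is $o_1$.

Give $o_1$ depth 0. A path is determined by its range $w$ and the depth $t$ of its source. So the Fock space is
$$H=\overline{\operatorname{span}}\{e_w\otimes e_t:0\le t\le\operatorname{depth}(w)\},$$
and the path from $v$ to $w$ acts as $(e_{wv}\otimes I)|_H$.

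Fix $N$. In the $N$th tree, the vertices indexing $X_j$ have depth less than $l_j$, and those indexing $Y$ have depth $l_N$. Put $L=l_N+1$, with $\mathbb C^L=\operatorname{span}\{e_0,\dots,e_{l_N}\}$. Let $Q_j$ project onto $\operatorname{span}\{e_0,\dots,e_{l_j-1}\}$. Extend the $T_j$ by zero and define
$$\widetilde T=\sum_j(T_j\otimes Q_{j-1})\big|_H.$$
Its range lies in $Y\otimes\mathbb C^L\subset H$.

By (9), $(\mathcal S\otimes I)|_H\subset\mathfrak L_G$. Suppose $y\perp\mathfrak L_Gx$. Then the component of $x$ in $X\otimes\mathbb C^L$ and the component of $y$ in $Y\otimes\mathbb C^L$ satisfy the hypotheses of Lemma 5.2. Hence $\beta_{\mathfrak L_G}(\widetilde T)\le2$.

Now take the corner from $X\otimes e_0$ to $Y\otimes e_0$. This sends $\widetilde T$ to $T$ and $\mathfrak L_G$ into $\mathcal S$. Lemma 5.1 gives $\operatorname{dist}(\widetilde T,\mathfrak L_G)\ge\sqrt{N/2}$. Since $N$ is arbitrary, $\mathfrak L_G$ is not hyperreflexive. ∎

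### 6.3. Complete hyperreflexivity

**Lemma 6.1.** *Let $\mathcal B\subset M_p$ be a unital algebra spanned by matrix units, with at most $L/2$ of them in each row. Then $\kappa(\mathcal B\otimes I_L)\le4+\sqrt2$.*

*Proof.* Averaging over conjugation by the unitaries $I\otimes u$ does not increase $\beta$. By (P2), it moves an operator by at most $4\beta$. It therefore suffices to prove
$$\operatorname{dist}(Z,\mathcal B)\le\sqrt2\,\beta_{\mathcal B\otimes I}(Z\otimes I)\qquad(Z\in M_p).$$

A functional of norm one annihilating $\mathcal B$ can be written as
$$\phi(Z)=\sum_{s,t}Z_{st}\langle a_t,b_s\rangle,\qquad a_t,b_s\in\mathbb C^p,\qquad\sum\|a_t\|^2=\sum\|b_s\|^2=1.$$
Here $b_s$ is orthogonal to $K_s=\operatorname{span}\{a_t:e_{st}\in\mathcal B\}$. Put $\theta_s=1-(\dim K_s)/L\ge1/2$.

Let $\Gamma$ be an $L\times p$ matrix of independent centred complex Gaussians of variance $1/L$. Let $\Pi_s$ project onto $(\Gamma K_s)^\perp$. Almost surely $\Pi_s$ has rank $\theta_sL$, and it is independent of $\Gamma|_{K_s^\perp}$. Consequently
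$$\mathbb E\langle\Gamma a,\Pi_s\Gamma b_s\rangle=\theta_s\langle a,b_s\rangle\qquad(a\in\mathbb C^p).$$
Indeed, this follows from independence for $a\in K_s^\perp$, and both sides vanish for $a\in K_s$.

Put $x=(\Gamma a_t)_t$ and $y=(\theta_s^{-1}\Pi_s\Gamma b_s)_s$. Then $y\perp(\mathcal B\otimes I)x$, and
$$\mathbb E\langle(Z\otimes I)x,y\rangle=\phi(Z),\qquad\mathbb E\|x\|^2=1,\qquad\mathbb E\|y\|^2\le2.$$
Cauchy–Schwarz gives the required estimate. ∎

For each $N$, take $L=2(N+1)$ and $m_1=\dots=m_N=m=3NL^2$ in Section 5. Then
$$\mathcal S=\mathcal S_0\otimes M_{n\times m},$$
where $\mathcal S_0$ consists of the maps $(x_j)\mapsto\sum b_jx_j$ from $X^0=\bigoplus_jL^2(\mathcal F_j)$ to $Y^0=L^2(\Omega)$, with arbitrary scalar functions $b_j$. The space $\mathcal S_0$ is spanned by matrix units, with exactly $N$ in each row.

On $X^0\oplus Y^0$, let $\mathcal B_N$ be the span of the diagonal matrices and the corner $\mathcal S_0$. This is a unital algebra with at most $N+1$ matrix units in each row. Form the $\ell^\infty$ direct sum
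$$\mathcal A=\bigoplus_{N\ge1}\mathcal B_N\otimes I_{2(N+1)}.$$
Lemma 6.1 and (P1) give $\kappa(\mathcal A)\le6+\sqrt2<8$.

Embed $\mathbb C^m$ and $\mathbb C^n$ in $\ell^2$. This exhibits $\mathcal S\otimes I_L$ as a corner of $\mathcal A\bar\otimes B(\ell^2)$ satisfying the hypothesis of (P3). By (8),
$$\kappa(\mathcal A\bar\otimes B(\ell^2))\ge\sqrt{N/8}\qquad\text{for every }N.$$
This completes the proof of Theorem C. ∎
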